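\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathpazo,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\ba}{\overline}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\bf Generalized K\"ahler metrics for Poisson structures of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}
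\maketitle

\begin{abstract}
A holomorphic Poisson structure $\sigma$ on a compact K\"ahler manifold is
known to deform the metric into generalized K\"ahler metrics with Poisson
tensor $t\sigma$, for small $t$. We show that such a deformation, of symplectic
type, exists for all real $t$ and in any given K\"ahler class precisely when
$\sigma$ pairs to zero with every holomorphic 2-form. This condition holds
whenever there is a positive Poisson line bundle, and whenever $h^{2,0}=0$.
Under it, the generalized K\"ahler cone coincides with the K\"ahler cone. We
close by discussing the cone of the remaining Poisson structures.
\end{abstract}

\section{Introduction}

This paper concerns the size of the Poisson tensor in generalized K\"ahler
geometry. Let $(M,I)$ be a compact complex manifold with a holomorphic Poisson
structure $\sigma$. Extending Hitchin's construction on Del Pezzo
surfaces~\cite{Hi}, Gualtieri~\cite[\S7]{G1} showed that a positive line bundle
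with a Poisson module structure deforms the associated K\"ahler metric into
generalized K\"ahler metrics with Poisson tensor $t\sigma$, for $|t|$ small.
The stability theorem of Goto~\cite{Go} and the later construction
of~\cite{G2} do without the line bundle, but they too are perturbative, as is
the recent existence theory of Apostolov, Pym and Streets~\cite{APS}. For large
$t$ we know of no existence theorem in the literature outside special
families, such as the toric and Ricci-flat ones~\cite{ASU,AFSU}.

We shall remove the restriction on $t$, and determine exactly when this is
possible. Call $\sigma$ \emph{traceless} if its pairing with every holomorphic
2-form vanishes. Our main result, Theorem~\ref{main}, says that \emph{if
$\sigma$ is traceless, then every K\"ahler form $\omega_0$ belongs to a smooth
family of cohomologous symplectic forms $F_t$, $t\in\RR$, defining generalized
K\"ahler structures with Poisson tensor $t\sigma$}. If $\sigma$ is not
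traceless there is no such family, even if the class of $F_t$ may acquire a
component of type $(2,0)+(0,2)$. A positive Poisson line bundle forces $\sigma$
to be traceless, so the theorem applies to every manifold treated
in~\cite[\S7]{G1}.

The forms $F_t$ are found by solving an equation of Monge--Amp\`ere type, which
contains a term penalizing the angle between the two complex structures. We
introduce it in Section~\ref{eqsec}. Its estimates rest on two results. First,
a nonlinear variant of the K\"ahler--Ricci flow produces, in every K\"ahler
class, metrics for which a traceless $\sigma$ is arbitrarily small
(Section~\ref{flowsec}). Second, a taming form with small $(2,0)$ part has an
approximate K\"ahler potential (Section~\ref{tamesec}).

Several of our tools are borrowed. Without the penalty, the equation is
modelled on the generalized Calabi--Yau equation studied in~\cite{AFSU}. We
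apply the maximum principle to a $(1,0)$-form potential, and we combine a
Schwarz lemma with exponential integrability; both devices have close parallels
in the work of Streets on pluriclosed flow~\cite{S1,S2}. Section~\ref{tamesec}
adapts to non-closed forms arguments of Chiose~\cite{Ch2}, Popovici~\cite{Po}
and Demailly--P\u{a}un~\cite{DP}.

In the last section we consider which classes carry generalized K\"ahler
structures when $\sigma$ is not traceless. There our answer is only partial.

\section{Positive forms and their brackets}

Throughout, $(M,I)$ is a compact connected complex manifold of dimension
$n\geq2$, with a K\"ahler form $\omega_0=ih_{a\bar b}\,dz^a\wedge d\bar z^b$
and a holomorphic Poisson structure $\sigma=IQ+iQ$. We put $\alpha=[\omega_0]$
and, in coordinates, $m=\log\det h$. Two-forms and bivectors are regarded as
bundle maps, and their norms are operator norms.

\begin{defn}
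A closed real 2-form $F$ is \emph{compatible} with $\sigma$ when $J=I+QF$
satisfies $FJ+I^*F=0$ and $g=-\tfrac12F(I+J)$ is positive-definite.
\end{defn}

By~\cite[\S\S5--6]{G1}, $J$ is then a complex structure, $JQ+iQ$ is holomorphic
Poisson for $J$, and $(g,I,J)$ is generalized K\"ahler. The structures obtained
in this way are exactly those of symplectic type. We refer to $\sigma$ as their
Poisson tensor.

The relation $FJ=-I^*F$ gives $g(X,X)=F(X,IX)=F(X,JX)$, so that $F$ tames both
$I$ and $J$. For invertible $F$, this relation reads
$Q=-(F^{-1}I^*+IF^{-1})=4\,\mathrm{Im}\,(F^{-1})^{2,0}$. Hence \emph{a closed
form $F$ is compatible with $\sigma$ if and only if it tames $I$ and
$(F^{-1})^{2,0}=\sigma/4$.}

For any closed taming form $F$, we put $\Pi=-iF^{-1}$ and $[f,u]=\Pi(df,du)$.
This is a Poisson bracket on complex functions, with
$\ba{[f,u]}=[\bar u,\bar f]$. In holomorphic coordinates we write
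\[
\gamma^{a\bar b}=[z^a,\bar z^b],\qquad \tau^{ab}=[z^a,z^b].
\]
Taming means that $\gamma$ is a Hermitian metric on $T^*_{1,0}$, and
compatibility means that $\tau=-\tfrac i4\sigma$.

At a given point, a linear change of coordinates makes $\gamma$ the identity
and $\tau$ real and block diagonal, with blocks of size at most two. We call
this a \emph{normal frame}, and put
\[
x_a=\textstyle\sum_b|\tau^{ab}|^2,\qquad y_a=1+x_a .
\]
Note that $x_a=x_b$ whenever $\tau^{ab}\neq0$. The matrix
$\left(\begin{smallmatrix}\tau&1\\-1&-\tau\end{smallmatrix}\right)$ of $\Pi$
has diagonal square, with entries $-y_a$. Therefore the type decomposition
$F=\beta+\omega+\bar\beta$ satisfies
\begin{equation}\label{normal}
\omega=i\sum_a y_a^{-1}dz^a\wedge d\bar z^a,\qquad
|\beta|_\omega=|\tau|_\gamma=\max_a\sqrt{x_a},\qquad
|\tau|_\omega=\max_a\frac{\sqrt{x_a}}{y_a}\leq\frac12 .
\end{equation}

\begin{defn}
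The Poisson structure $\sigma$ is \emph{traceless} when the constant
$\tr(\sigma\Omega)$ vanishes for every holomorphic 2-form $\Omega$.
\end{defn}

The first part of the next proposition is known; see~\cite{LZ}.

\begin{prop}\label{coh}
Let $F$ be a closed form taming $I$.
\begin{itemize}
\item[(a)] The Hodge component $[F]^{1,1}$ is a K\"ahler class.
\item[(b)] If $F$ is compatible with $\sigma$, then for each holomorphic 2-form
$\Omega$,
\begin{equation}\label{constraint}
8n\,[\Omega]\cdot[F]^{n-1}=\tr(\sigma\Omega)\,[F]^n .
\end{equation}
Consequently $[F]$ has type $(1,1)$ if and only if $\sigma$ is traceless.
\item[(c)] If $F$ is compatible with $\sigma$ and $[F]^{1,1}=\alpha$, then
$|\tr(\sigma\Omega)|\leq2n\sup|\Omega|_{\omega_0}$.
\end{itemize}
\end{prop}
\begin{proof}
Choose $\kappa>0$ with $\omega\geq\kappa\omega_0$. Let $s\geq0$ be least such
that $\alpha_s=[F]^{1,1}+s\alpha$ is nef. On an irreducible subvariety $Z$ of
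dimension $k$ we have
$\int_Z\alpha_s^k\geq\kappa\int_Z\alpha_s^{k-1}\alpha\geq\dots\geq
\kappa^k\int_Z\alpha^k>0$. A nef class of positive volume on all subvarieties
is K\"ahler~\cite{DP}. So $s=0$, and (a) follows.

Equation~\eqref{constraint} is the integral of the pointwise identity
\begin{equation}\label{pointwise}
2n\,\Omega\wedge F^{n-1}=\tr(F^{-1}\Omega)\,F^n,
\end{equation}
in which only $(F^{-1})^{2,0}$ contributes to the trace. If $[F]$ has type
$(1,1)$, the left side of~\eqref{constraint} vanishes. Conversely, represent
$[F]$ by $F_1=\Omega_1+\omega_1+\ba\Omega_1$, with $\omega_1$ K\"ahler and
$\Omega_1$ holomorphic. Then $\Omega_1\wedge F_1^{n-1}$ is a positive
combination of the nonnegative forms
$(\Omega_1\wedge\ba\Omega_1)^j\wedge\omega_1^{n-2j}$, $j\geq1$, so its integral
vanishes only if $\Omega_1=0$. For (c), take $\omega_1=\omega_0$,
apply~\eqref{pointwise} to $F_1$, and use the last inequality
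in~\eqref{normal}.
\end{proof}

\section{A Monge--Amp\`ere equation for the bracket}\label{eqsec}

Fix a parameter $T\geq1$. To a pair $(\gamma,\tau)$ we associate
\[
B_a=\sqrt{1+T^2x_a},\qquad
\Psi=\sum_a\big(B_a-\log(1+B_a)\big),\qquad
\Phi=\Psi-\log\det\gamma .
\]
The function $\Psi$ is smooth and independent of coordinates, and
\begin{equation}\label{size}
\tfrac14\textstyle\sum_aB_a\leq\Psi\leq\sum_aB_a .
\end{equation}
Write $\Psi=\sum q(x_a)$. The profile $q$ has been chosen so that
$2x_aq'(x_a)=B_a-1$. Put $k_{ab}=T^2/(B_a+B_b)$, so that
$B_a-B_b=k_{ab}(x_a-x_b)$. In a normal frame, for skew $S$ and at $\zeta=0$,
\begin{equation}\label{derivs}
\begin{gathered}
\frac{\del\Phi}{\del\gamma^{a\bar b}}=-B_a\delta_{ab},\qquad
\del_\zeta\Psi(\gamma,\tau+\zeta S)=\sum q'(x_a)S^{ab}\ba{\tau^{ab}},\\
\del_\zeta\del_{\bar\zeta}\Psi(\gamma,\tau+\zeta S)
=\tfrac12\sum k_{ab}|S^{ab}|^2 .
\end{gathered}
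\end{equation}
For the last formula, the second variation of $\tr q(\tau\tau^*)$ gives
$|S^{ab}|^2$ the coefficient $q'(x_a)+x_b\,q'[x_a,x_b]$, where brackets denote
the divided difference. This is the divided difference of $xq'(x)$, which is
$k_{ab}/2$.

We shall look for compatible forms $F$ which satisfy
\begin{equation}\label{MA}
\Phi-m=\Psi-\log\det(\gamma h)=\lambda
\end{equation}
for some constant $\lambda$.

\subsection{A Bochner formula}

Let $F$ be a compatible solution of~\eqref{MA}. Let $A^{a\bar b}$ be the tensor
which is diagonal in a normal frame, with entries $A_a=B_ay_a$. Define
\[
\Delta=A^{a\bar b}\del_a\del_{\bar b},\qquad
V^b=\del_a\tau^{ab}+m_a\tau^{ab},\qquad P=\Delta+V+\ba V .
\]
Here $V$ is the modular vector field of $\tau$ for the volume form
$\omega_0^n$; it is globally defined and independent of $F$. We write
$\tr_Ah=A^{a\bar b}h_{a\bar b}$, and use $|\cdot|_A$ for the norms defined by
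$A$ on covectors and, dually, on vectors.

\begin{prop}\label{bochner}
The derivative of $\Phi$ with respect to $F$ in the direction
$i\del_J\delbar_Ju$ is $Pu$. Furthermore, let $w$ be a local holomorphic
function, and put $U^{ca}=\del_{\bar c}[z^a,\bar w]$. In a normal frame,
\begin{equation}\label{boch}
\begin{split}
P[w,\bar w]={}&\sum A_c|U^{ca}|^2
+\tfrac12\sum k_{ac}y_ay_c|U^{ca}-U^{ac}|^2+2\re\,[Vw,\bar w]\\
&+m_{a\bar b}\Big([z^a,w]\ba{[z^b,w]}-[z^a,\bar w]\ba{[z^b,\bar w]}\Big).
\end{split}
\end{equation}
\end{prop}
\begin{proof}
Keep the bracket fixed, and regard $E(z)=\Phi([z,\bar z],[z,z])-m(z)$ as an
operator on smooth $\CC^n$-valued maps $z$ near the coordinate map. Let
$E'(Y)$, $E^s(Y,Y')$ and $E''(Y,Y')$ be the derivatives $\del_\zeta$,
$\del_\zeta\del_{\zeta'}$ and $\del_\zeta\del_{\bar\zeta'}$ of
$E(z+\zeta Y+\zeta'Y')$ at the origin. The term $\Phi$ depends only on the
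$n$-tuple of covectors $p=dz$. Writing $\Phi'$ and $\Phi''$ for its holomorphic
derivative and its Levi form in $p$, we have
\[
E'(Y)=\Phi'(dY)-m_aY^a,\qquad E''(Y,Y)=\Phi''(dY,dY)-m_{a\bar b}Y^a\ba{Y^b}.
\]
Since $\Phi(Np)=\Phi(p)-\log|\det N|^2$ for invertible matrices $N$, every
matrix $N$ satisfies
\begin{equation}\label{frame}
\Phi'(Np)=-\tr N,\qquad\Phi''(Np,\cdot)=0 .
\end{equation}

We first show that the second-order operator $P_0u=-E'([z,u])$ is $P$. For real
$u$, the flow of the real vector field $i[\cdot,u]$ preserves the bracket, and
so commutes with $E$. Hence $[E,u]=-P_0u+\ba{P_0u}$. Since $E$ is constant,
$P_0$ is a real operator. If $u$ is holomorphic then so is $[z,u]$, and
\eqref{frame} gives $P_0u=Vu$. It remains to compare symbols. Take $u=l^2/2$,
where $l$ is real and vanishes at the point, and put $\xi=dl$. There
$d[z^a,u]=\Pi(dz^a,\xi)\xi$. This variation leaves $\tau$ unchanged to first
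order, so
\[
P_0u=\sum_aB_a\big|\bar\xi_a+\tau^{ab}\xi_b\big|^2=\sum_aA_a|\xi_a|^2 .
\]
The cross terms cancel because $B_a\tau^{ab}$ is skew. Thus $P_0=P$.

For real $u$, the vector field $X=IF^{-1}du$ satisfies $Xz^a=[z^a,u]$. Moving
$z$ along $X$ changes $E$ at the rate $-2Pu$. As $E$ is constant, this has the
same effect as moving $F$ in the direction
$-L_XF=dJ^*du=-2i\del_J\delbar_Ju$. This proves the first claim.

Invariance under Hamiltonian flows also gives
\[
[E'(Y),f]=E'([Y,f])+E^s(Y,[z,f])-E''(Y,[z,\bar f]),
\]
first for real $f$, and then for all $f$ by linearity. Put $Y=[z,u]$ and
skew-symmetrize in $u,f$. The symmetric term $E^s$ cancels, and the Jacobi
identity leaves
\[
P[u,f]=[Pu,f]+[u,Pf]+E''([z,f],[z,\bar u])-E''([z,u],[z,\bar f]).
\]
Now take $u=w$ and $f=\bar w$. By~\eqref{frame}, $\Phi''$ vanishes on $d[z,w]$.
So we need only identify $\Phi''(r,r)$, for $r^a=d[z^a,\bar w]$, with the first
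two sums in~\eqref{boch}.

Again by~\eqref{frame}, we may alter $r^a$ by $(1,0)$-forms. We therefore take
$r^a=\sum_cU^{ca}e^c$, where $e^c=d\bar z^c+\tau^{cd}dz^d$. These covectors
satisfy $\Pi(e^c,d\bar z^d)=0$ and
$\Pi(dz^d,e^c)=-\Pi(e^c,\bar e^d)=y_c\delta_{cd}$. Along $p+\zeta r$ we find
\[
\gamma^{a\bar b}_\zeta=\delta_{ab}-|\zeta|^2\sum_cy_cU^{ca}\ba{U^{cb}},\qquad
\tau_\zeta^{ca}=\tau^{ca}+\zeta(y_cU^{ca}-y_aU^{ac})+\zeta^2\Pi(r^c,r^a).
\]
By~\eqref{derivs},
\[
\Phi''(r,r)=\sum B_ay_c|U^{ca}|^2+\tfrac12\sum k_{ac}|y_cU^{ca}-y_aU^{ac}|^2 .
\]
The cross terms here agree with those in~\eqref{boch}. So do the coefficients
of $|U^{ca}|^2$, because $B_ay_c+k_{ac}y_c^2=B_cy_c+k_{ac}y_ay_c$.
\end{proof}

In a normal frame, let $U_e^{ca}=\del_{\bar c}\gamma^{a\bar e}$ be the tensor
$U$ for $w=z^e$, and let $S_e^{ca}=U_e^{ca}-U_e^{ac}$. We define global
functions
\[
\HH=\tfrac12\sum k_{ac}y_ay_c|S^{ca}_e|^2,\qquad
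v=h_{a\bar b}\gamma^{a\bar b},\qquad \ell=\log(1+v).
\]

\begin{corollary}\label{ineqs}
Suppose that all $x_a\leq1$. Then $v\leq\tr_Ah\leq8\Psi v$, and
\begin{align}
P\ell&\geq-C(1+\tr_Ah),\label{schwarz}\\
P\Psi&\geq\HH-C\tr_Ah,\label{Ppsi}\\
|V|_A^2&\leq CT^{-2}\big(|\del\Psi|_A^2+\Psi\HH\big).\label{drift}
\end{align}
The constant $C$ depends only on $(M,I,\omega_0)$ and a bound for $\sigma$, and
not on $T$.
\end{corollary}
\begin{proof}
The first claim follows from $1\leq A_a\leq8\Psi$.

For holomorphic $w$ we have $\del_{\bar c}[w,\bar w]=w_aU^{ca}$, so that
$|\del[w,\bar w]|_A^2\leq[w,\bar w]\sum A_c|U^{ca}|^2$. Sum~\eqref{boch} as $w$
runs over K\"ahler normal coordinates for $h$. Since $|\tau|_h\leq v$, the
terms involving $V$, $m$ and the curvature of $h$ are at most $Cv(1+\tr_Ah)$ in
absolute value. The Cauchy--Schwarz inequality then gives
$Pv\geq|\del v|_A^2/v-Cv(1+\tr_Ah)$, which implies~\eqref{schwarz}.

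Next sum~\eqref{boch} over $w=z^e$ in a normal frame. Using
$\del_{\bar b}V^e=m_{a\bar b}\tau^{ae}$ and $\del_eV^e=-Vm$, we obtain
$P\log\det\gamma=\HH-2\re Vm-\sum y_am_{a\bar a}$. By~\eqref{MA} this says that
$P\Psi=\HH+\sum(A_a-y_a)m_{a\bar a}$, which gives~\eqref{Ppsi}.

Finally, the Jacobi identity for $z^c,z^a,\bar z^e$ reads
$\del_e\tau^{ca}=S_e^{ca}+\tau^{cd}\del_d\gamma^{a\bar e}
-\tau^{ad}\del_d\gamma^{c\bar e}$. Contracting $e$ with $c$ and
using~\eqref{MA}, we get
\[
V^a=S_c^{ca}+\tfrac12\tau^{cd}\ba{S_a^{dc}}+\tau^{da}\del_d\Psi .
\]
The first two terms have squared norm at most $C\sum|S|^2\leq CT^{-2}\Psi\HH$,
since $k_{ac}\geq T^2/8\Psi$. The third has squared norm at most
$T^{-2}|\del\Psi|_A^2$, since $T^2x_a\leq A_a^2$.
\end{proof}

\subsection{Regularity}

The proof of the Evans--Krylov theorem uses concavity only to produce
subsolutions, and these are supplied here by~\eqref{boch}. We state the
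conclusion so as to cover a parabolic equation as well.

\begin{lemma}\label{EK}
Fix $T$ and a bounded holomorphic $\tau$ on a coordinate ball. Let $\gamma$ be
a smooth Hermitian matrix function, possibly depending on a time $s$, with
$C^{-1}\leq\gamma\leq C$. Suppose that
\[
\big(\mathsf a^{a\bar b}(z,\gamma)\del_a\del_{\bar b}+X-\del_s\big)\gamma
=\mathcal Q(z,\gamma,d\gamma)\geq-C ,
\]
where $\mathsf a>0$, the vector field $X$ and $\mathcal Q$ are smooth, and
$\mathcal Q$ is a polynomial of degree at most two in $d\gamma$. If
$\Phi(\gamma,\tau)$ is bounded in a H\"older norm, then all derivatives of
$\gamma$ satisfy interior bounds.
\end{lemma}
\begin{proof}
The matrices $-\del\Phi/\del\gamma$ lie in a compact convex set of positive
matrices. By the Motzkin--Wasow lemma, there is a finite set of vectors $\xi_j$
such that the $\xi_j\otimes\bar\xi_j$ span the Hermitian matrices and express
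each member of this compact set with coefficients in a fixed interval
$[C^{-1},C]$. Put $u_j=\gamma(\xi_j,\bar\xi_j)$. For points $p,p'$ in a
parabolic cylinder of radius $R$, the mean value theorem gives
\[
\textstyle\sum_jc_j\big(u_j(p)-u_j(p')\big)=O(R^\theta),\qquad
C^{-1}\leq c_j\leq C,
\]
for some $\theta>0$. Hence
$u_l-\inf u_l\leq C\sum_j(\sup u_j-u_j)+CR^\theta$ on the cylinder. Each $u_j$
is a subsolution up to a bounded term, so the weak Harnack inequality applies
to $\sup u_j-u_j$. For the sum $O(R)$ of the oscillations of the $u_j$, this
yields $O(R)\leq C\big(O(R)-O(R/4)+R^\theta\big)$. A H\"older bound for
$\gamma$ follows, exactly as in~\cite[\S17.4]{GT} and~\cite[Ch.~XIV]{Li}.

If the interior gradient bound failed, rescaling would give solutions on a unit
cylinder with $|d\gamma|\leq2$, with $|d\gamma|=1$ at the centre, and with
oscillation tending to zero. Their right-hand sides would be bounded,
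contradicting the linear $C^{1,\theta}$ estimate. The linear and Schauder
estimates now give the higher derivatives.
\end{proof}

\section{K\"ahler metrics with small Poisson tensor}\label{flowsec}

In this section $\tau=-\tfrac i4\sigma$, and $\gamma$ is the inverse of a
K\"ahler metric $g$ rather than part of a bracket.

\begin{theorem}\label{small}
If $\sigma$ is traceless, then for each $\kappa>0$ there is a K\"ahler form
$\omega_1\in\alpha$ with $\sup|\sigma|_{\omega_1}\leq\kappa$.
\end{theorem}
\begin{proof}
Choose $s_0>0$ so that $\hat\omega_s=\omega_0+(s-s_0)\ddb m\geq\tfrac12\omega_0$
on $[0,s_0]$. Let $g$ be the metric of $\hat\omega_s+\ddb\phi$, where
\[
\dot\phi=\Phi-m,\qquad\phi|_{s=0}=0 .
\]
Thus $\del_sg_{j\bar l}=\Phi_{j\bar l}$. The initial metric is independent of
$T$, and the class at time $s_0$ is $\alpha$. By~\eqref{derivs} the flow is
parabolic, with linearization
$\Box=\del_s-B^{a\bar b}\del_a\del_{\bar b}$, where
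$B=(1+T^2\tau\tau^*)^{1/2}$ in a unitary frame. We compute at the centre of
K\"ahler normal coordinates for $g$ which give a normal frame. There,
by~\eqref{derivs},
\begin{equation}\label{boxg}
\Box g_{j\bar l}=\tfrac12\sum k_{ab}\,\del_j\tau^{ab}\,\ba{\del_l\tau^{ab}} .
\end{equation}
Since $\Box\Phi=0$, it follows that $\Box\Psi=-\Box\log\det g\leq0$.

\emph{A heat equation for 1-forms.} Suppose that a $(1,0)$-form $\eta$
satisfies
\begin{equation}\label{heat}
\del_s\eta_j=B^{a\bar b}\del_{\bar b}(\del_a\eta_j-\del_j\eta_a)
+\del_j\big(B^{a\bar b}\del_{\bar b}\eta_a\big),
\end{equation}
that is, $\Box\eta_j=\del_jB^{a\bar b}\,\del_{\bar b}\eta_a$. Put
$S=\sum\bar\eta_j\del_j\tau$. Differentiating $B^2$ gives
$\sum\bar\eta_j\del_jB^{a\bar b}=k_{ab}(S\tau^*)^{a\bar b}$. So
by~\eqref{boxg},
\[
\Box|\eta|^2=-\sum B_a|\nabla_a\eta_j|^2-\sum B_b|\del_{\bar b}\eta_a|^2
+2\re\sum k_{ab}(S\tau^*)^{a\bar b}\del_{\bar b}\eta_a
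-\tfrac12\sum k_{ab}|S^{ab}|^2 .
\]
Now $T^2x_b\leq B_b^2$ and $|S^{ab}|=|S^{ba}|$, and hence
\[
\sum\frac{k_{ab}^2}{B_b}\big|(S\tau^*)^{a\bar b}\big|^2
=\sum\frac{k_{ab}^2x_b}{B_b}|S^{ab}|^2
\leq\sum\frac{k_{ab}B_b}{B_a+B_b}|S^{ab}|^2=\tfrac12\sum k_{ab}|S^{ab}|^2 .
\]
Completing the square, we conclude that
\begin{equation}\label{eta}
\Box|\eta|^2\leq-\sum B_a|\nabla_a\eta_j|^2 .
\end{equation}

\emph{Existence up to time $s_0$.} In this paragraph constants may depend on
$T$. The function $\Psi$ is bounded because $\Box\Psi\leq0$, and $\phi$ is then
bounded by the maximum principle. We have
\[
|\Box\dot\phi|\leq C\tr_Bh,\qquad
\Box\phi\geq\dot\phi-C+\tfrac12\tr_Bh .
\]
For $N$ large, $\Box(\dot\phi-N\phi)\leq C-N\dot\phi$ and
$\Box(\dot\phi+N\phi)\geq N\dot\phi-C$. Therefore $\dot\phi$ is bounded, and
so is $\log\det(\gamma h)$. Local holomorphic 1-forms solve~\eqref{heat}.
So~\eqref{eta} gives $\Box\log v\leq C\tr_Bh$, as in the proof
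of~\eqref{schwarz}. The maximum principle for $\log v-N\phi$ now bounds $v$,
and $g$ is uniformly equivalent to $h$. The Krylov--Safonov theorem bounds
$\dot\phi=\Phi-m$ in a H\"older norm. The computation above, with $\eta=dw$ for
linear functions $w$, is a system of the kind required by Lemma~\ref{EK}. Hence
the flow is smooth on $[0,s_0]$.

\emph{Decay of $\tau$.} Consider the $(2,0)$-form
$\rho_{jl}=\ba{\tau^{ab}}g_{j\bar a}g_{l\bar b}$, which is $\del$-closed.
Tracelessness says that it is orthogonal to all holomorphic 2-forms. At $s=0$
we may therefore write $\rho=\del\eta_0$, with $\eta_0$ independent of $T$.

The global vector field $W^b=\del_a\tau^{ab}+\tau^{ab}\Phi_a$ satisfies
$\del_{\bar j}W^b=\tau^{ab}\del_sg_{a\bar j}$. It follows that
$\del_s\rho=\del\nu$, where $\nu_l=\ba{W^b}g_{l\bar b}$. We now use the Poisson
condition
\[
\tau^{ab}\del_a\tau^{cd}+\tau^{ac}\del_a\tau^{db}+\tau^{ad}\del_a\tau^{bc}=0 .
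\]
Contracting it with $q'(x_c)\ba{\tau^{cd}}$ and using~\eqref{derivs}, we find
$\tau^{ab}\Psi_a=\sum_c(B_c-1)\del_c\tau^{cb}$. Thus
$W^b=\sum_cB_c\del_c\tau^{cb}$ at the centre of our coordinates. Invariantly,
\[
\nu_l=B^{a\bar b}\del_{\bar b}\rho_{al}.
\]
Put $\eta=\eta_0+\int_0^s\nu\,ds+\del f$, where $f$ solves the linear parabolic
equation $\del_sf=B^{a\bar b}\del_{\bar b}\eta_a$ with $f|_{s=0}=0$. Then
$\del\eta=\rho$, and $\eta$ satisfies~\eqref{heat}.

Order the frame so that $|\tau^{12}|^2=x_1$ is the largest of the $x_a$. Since
$\nabla_1\eta_2-\nabla_2\eta_1=\rho_{12}$ and $\Psi\leq nB_1$,
\[
\sum B_a|\nabla_a\eta_j|^2\geq\tfrac12B_1x_1=\frac{B_1^3-B_1}{2T^2}
\geq\frac1{2T^2}\Big(\frac{\Psi^3}{2n^3}-1\Big).
\]
Together with~\eqref{eta} and $\Box\Psi\leq0$, this gives
$\Box(s\Psi^3+4n^3T^2|\eta|^2)\leq2n^3$. At time $s_0$ we obtain
$\Psi^3\leq CT^2$, with $C$ now independent of $T$. By~\eqref{size},
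$|\tau|_g\leq4\Psi/T\leq CT^{-1/3}$, and we let $T$ be large.
\end{proof}

\begin{remark}
At a minimum of its potential, $\omega_1\geq\omega_0$. So the theorem forces a
traceless $\sigma$ to vanish somewhere. The converse is clear, and
``traceless'' may therefore be read throughout as ``having a zero''.
\end{remark}

\section{Taming forms of nearly pure type}\label{tamesec}

Let $Z$ be a compact connected complex manifold of dimension $k$. By a
\emph{test form} we mean a positive-definite $\del\delbar$-closed
$(k-1,k-1)$-form. We use two known results.
\begin{itemize}
\item (Lamari~\cite[Lemme 3.3]{La}.) Let $\theta$ be a smooth real
$(1,1)$-form, not necessarily closed. If $\int\theta\wedge\Theta\geq0$ for all
test forms $\Theta$, then $\theta+\ddb\psi\geq0$ for some distribution $\psi$.
\item (Tosatti--Weinkove~\cite{TW}.) For any Hermitian form $\chi_0$ and any
volume form, there is a smooth $\chi=\chi_0+\ddb u>0$ such that $\chi^k$ is a
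constant multiple of that volume form.
\end{itemize}
The next lemma is the argument of~\cite{Ch2,Po}.

\begin{lemma}\label{CP}
Given Hermitian forms $\chi_0,\varpi$ and a test form $\Theta$, there is a
smooth $\chi=\chi_0+\ddb u>0$ with
\[
\int\chi^k\int\varpi\wedge\Theta\leq
k\int\chi_0\wedge\Theta\int\chi^{k-1}\wedge\varpi .
\]
\end{lemma}
\begin{proof}
Solve $\chi^k=b\,\varpi\wedge\Theta$ with $b$ constant, and let
$f=\tr_\chi\varpi$. Since $\varpi\leq f\chi$, the right side is at least
$b\int f^{-1}\varpi\wedge\Theta\int f\varpi\wedge\Theta$. Now apply the
Cauchy--Schwarz inequality.
\end{proof}

\begin{corollary}\label{current}
If $F=\beta+\omega+\bar\beta$ is a closed taming form whose class is K\"ahler,
then this class contains a closed $(1,1)$-current $S\geq\omega/n$.
\end{corollary}
\begin{proof}
Take $\chi_0\in[F]$ K\"ahler and $\varpi=\omega$. Then
$\int\chi^{n-1}\wedge\omega=\int\chi^n$, and Lamari's lemma applies to
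$\chi_0-\omega/n$.
\end{proof}

The following result is our substitute for a K\"ahler potential.

\begin{prop}\label{sandwich}
For each $\delta>0$ there is $\eps(n,\delta)>0$ with the following property. If
$F=\beta+\omega+\bar\beta$ is a closed taming form in the class $\alpha$, and
$|\beta|_\omega\leq\eps(n,\delta)$, then there are smooth functions $u_\pm$
with
\[
\delta\omega_0\pm(\omega_0-\omega)+\ddb u_\pm>0 .
\]
\end{prop}
\begin{proof}
Fix the sign, and put $\theta_r=r\omega_0\pm(\omega_0-\omega)$. The set of
$r\geq\delta$ for which $\theta_r+\ddb u>0$ has a smooth solution is relatively
open, and contains all large $r$. It suffices to show that it contains its
infimum, which we now denote by $r$.

Let $Z\subset M$ be an irreducible subvariety of dimension $k\geq1$. Pull all
forms back to a resolution $\tilde Z$, with K\"ahler form $\varpi$. For
$0<\kappa\leq1$, the choice of $r$ provides positive forms
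$\chi=\theta_r+\kappa\varpi+\ddb u$ on $\tilde Z$. For any such form,
$\hat\chi=\chi\mp(\beta+\bar\beta)$ is closed, with class
$r\alpha+\kappa[\varpi]$. We have $|\beta|_{\chi+\omega}\leq\eps\leq1$.
Expanding by type, and using the positivity of $(\beta\wedge\bar\beta)^j$, we
obtain
\[
\hat\chi^k\leq\chi^k+C_n\eps^2(\chi+\omega)^k,\qquad
(\chi+\omega)^k\leq(\hat\chi+F)^k,\qquad
\chi^{k-1}\wedge\varpi\leq\hat\chi^{k-1}\wedge\varpi .
\]
Choose $\eps$ so that $C_n\eps^2(1+1/\delta)^n\leq\tfrac12$. Then
\[
\int\chi^k\geq\tfrac12r^k\int_Z\alpha^k-O(\kappa),\qquad
\int\chi^{k-1}\wedge\varpi=O(1),
\]
uniformly in $u$. For small $\kappa$, Lemma~\ref{CP} gives
$\int\varpi\wedge\Theta\leq C\int(\theta_r+\kappa\varpi)\wedge\Theta$, with $C$
independent of $\Theta$ and $\kappa$. We let $\kappa\to0$ and apply Lamari's
lemma, obtaining a quasi-plurisubharmonic $\psi$ on $\tilde Z$ with
$\theta_r+\ddb\psi\geq\varpi/C$. By Demailly's regularization
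theorem~\cite{De}, after increasing $C$ we may take $\psi$ to be smooth outside
a proper analytic subset. Given any larger proper analytic subset, we may also
make $\psi$ tend to $-\infty$ along it, by adding a small multiple of a
quasi-plurisubharmonic function with logarithmic poles there.

We now glue, following~\cite{DP}. We claim that for each closed analytic subset
$Z\subset M$ there is $u\in C^\infty(M)$ such that $\theta_r+\ddb u$ is
positive on $TM|_Z$. The case $Z=M$ finishes the proof.

The claim is clear for finite sets, and we argue by induction on dimension.
Apply the previous paragraph to the top-dimensional components of $Z$. We get
an analytic subset $Z'$ of smaller dimension, with $Z\setminus Z'$ smooth, and
a smooth function $\psi$ on $Z\setminus Z'$ which tends to $-\infty$ at $Z'$
and satisfies $\theta_r+\ddb\psi>0$. By induction, there is $u'$ with
$\theta_r+\ddb u'>0$ on a neighbourhood $U$ of $Z'$. Subtracting a constant, we
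may assume $u'<\psi-1$ on $Z\setminus U$. The regularized maximum of $\psi$ and
$u'$ is then strictly $\theta_r$-plurisubharmonic on $Z\setminus Z'$, and it
equals $u'$ near $Z'$. Extend it to a smooth function on $M$ which equals $u'$
near $Z'$. Finally, add a large multiple of $\sum_j\varrho_j\sum_l|f_{jl}|^2$,
where $\varrho_j$ is a partition of unity and the $f_{jl}$ generate the ideal
of $Z$ near the support of $\varrho_j$. The complex Hessian of this sum is
nonnegative along $Z$, with kernel $TZ$ at smooth points. This supplies
positivity in the normal directions, and proves the claim.
\end{proof}

\section{A priori estimates}

Assume that $\sigma$ is traceless. By a \emph{solution at $(t,T)$} we mean a
form $F\in\alpha$ which is compatible with $t\sigma$ and satisfies~\eqref{MA}.
We measure it by
\[
\mathcal N(F)=\sup_M\,(\ell^2+\Psi^2)^{1/2}.
\]
We begin with a form of the Alexandrov maximum principle, used as
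in~\cite{Bl}.

\begin{lemma}\label{ABP}
Let $F$ be a solution, and let $\psi$ be a smooth function with
$\Delta\psi\geq\tfrac12\tr_Ah-K$, where $K\geq1$. Then for $p>0$,
\[
p\sup\psi\leq\log\int e^{p\psi}\omega_0^n+2n\log K+2\lambda+C(1+p),
\]
where $C$ depends only on $(M,I,\omega_0)$.
\end{lemma}
\begin{proof}
On a unit coordinate ball centred at a maximum of $\psi$, put
$f=\sup\psi-\psi+\kappa|z|^2$. Here $\kappa>0$ is fixed so that
$\kappa\,\ddb|z|^2\leq\tfrac12\omega_0$, and hence $\Delta f\leq K$. Let
$\Gamma$ be the set where $f$ has a supporting plane from below of slope less
than $\kappa/2$. Since $f(0)=0$ and $f\geq\kappa$ on the boundary, every such
slope occurs. So $\int_\Gamma\det D^2f\geq C^{-1}$. On $\Gamma$ we have
$f\leq\kappa$ and $D^2f\geq0$, and therefore
\[
\det D^2f\leq C(\det f_{a\bar b})^2\leq CK^{2n}(\det A)^{-2}
\leq CK^{2n}e^{2\lambda}.
\]
The last step uses $A\geq\gamma$ and~\eqref{MA}. Thus
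$\psi\geq\sup\psi-\kappa$ on a set of volume at least
$C^{-1}K^{-2n}e^{-2\lambda}$.
\end{proof}

\begin{prop}\label{apriori}
For each $R>0$ there are $\eps>0$ and $T_0$ such that, for $|t|\leq R$ and
$T\geq T_0$, every solution at $(t,T)$ with $\mathcal N(F)\leq\eps T$ satisfies
$\mathcal N(F)\leq\eps T/2$. For fixed $T$, these solutions form a compact set
in the $C^\infty$ topology.
\end{prop}
\begin{proof}
Put $\Lambda=\eps T$, and take $\eps\leq\tfrac14$ and $\Lambda\geq1$.
By~\eqref{normal} and~\eqref{size},
$|\beta|_\omega=\max\sqrt{x_a}\leq4\eps\leq1$. Constants $C$ below are
independent of $\eps$, $T$, $t$ and $F$. The notation $o(T)$ refers to
$T\to\infty$ with $\eps$ fixed, and is uniform in $t$ and $F$.

\emph{The constant $\lambda$.} Given $\kappa>0$, Theorem~\ref{small} provides a
K\"ahler form $\omega_1\in\alpha$ with $|\tau|_{\omega_1}\leq\kappa$ for all
$|t|\leq R$. Since $\int\omega\wedge\omega_1^{n-1}=\int\omega_1^n$, there is a
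point where $\omega\leq n\omega_1$. There the metric dual to $\gamma$ is at
most $2n\omega_1$, so $\sqrt{x_a}\leq2n\kappa$. Evaluating~\eqref{MA} at this
point gives $\lambda\leq2n^2\kappa T+C(\kappa)$. As $\kappa$ is arbitrary, we
deduce, using~\eqref{MA} again, that
\begin{equation}\label{lam}
\lambda\leq o(T),\qquad\Psi\leq n\ell+o(T).
\end{equation}

\emph{Removing the drift.} Put $G=(\ell^2+\Psi^2)/\Lambda$ and
$D=|\del\ell|_A^2+|\del\Psi|_A^2+\Psi\HH$. We have $0\leq\ell,\Psi\leq\Lambda$,
so Corollary~\ref{ineqs} gives
\[
PG\geq\frac{2D}{\eps T}-C_1(1+\tr_Ah),\qquad
|(V+\ba V)G|\leq4|V|_A\big(|\del\ell|_A+|\del\Psi|_A\big)\leq\frac{C_2D}T .
\]
We require $\eps\leq2/C_2$, and obtain
\begin{equation}\label{DG}
\Delta G\geq-C_1(1+\tr_Ah).
\end{equation}

\emph{An integral bound.} By~\cite{Ti} there is $a>0$ such that
$\int e^{-a\varphi}\omega_0^n\leq C$ for every $\omega_0$-plurisubharmonic
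$\varphi$ with $\sup\varphi=0$. Set
\[
N=2C_1+2,\qquad p=16n,\qquad\delta=\min\big(\tfrac12,\tfrac a{2pN}\big),
\]
and fix $\eps$ so that, in addition, $4\eps\leq\eps(n,\delta)$. Let $u_\pm$ be
given by Proposition~\ref{sandwich}. Then $u_+$ is
$2\omega_0$-plurisubharmonic, and $w=u_++u_-$ is
$2\delta\omega_0$-plurisubharmonic. Normalize by $\sup u_+=\sup w=0$, so that
$w\leq u_-\leq-u_+$. The trace of $\omega$ with respect to $A$ is
$\sum B_a\leq4\Lambda$, and hence
\begin{equation}\label{Du}
\Delta u_-\geq\tfrac12\tr_Ah-4\Lambda .
\end{equation}
Since $\int e^{au_-/2}\omega_0^n\leq C$, Lemma~\ref{ABP} and~\eqref{lam} show
that $\sup u_-\leq o(T)$.

At a maximum of $G+Nu_-$, the inequalities~\eqref{DG} and~\eqref{Du} give
$v\leq\tr_Ah\leq C\Lambda$. At that point $\ell$ is $o(T)$, and so are $\Psi$
and $G$, by~\eqref{lam}. Therefore $G\leq o(T)-Nu_-\leq o(T)-Nw$ everywhere.
By the choice of $\delta$,
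\[
\log\int e^{pG}\omega_0^n\leq o(T).
\]

\emph{The pointwise bound.} We have $\tr_Ah\leq8\Lambda e^\Lambda$. So
by~\eqref{DG}, Lemma~\ref{ABP} applies to $G$ with $K=C\Lambda e^\Lambda$. It
gives $16n\sup G\leq2n\Lambda+o(T)$. For large $T$ we conclude that
$\sup G\leq\Lambda/4$, that is, $\mathcal N(F)\leq\Lambda/2$.

Finally, fix $T$. The bound on $\ell$ bounds $\gamma$ from above.
Then~\eqref{MA} and~\eqref{lam} bound $|\lambda|$, and bound $\gamma$ from
below. By~\eqref{boch} for linear functions $w$, Lemma~\ref{EK} applies
uniformly in $t$. This bounds all derivatives of $\gamma$, and hence of $F$.
\end{proof}

\section{Construction of the metrics for all time}

We continue to assume that $\sigma$ is traceless, and solve~\eqref{MA} by
continuity in $t$. The deformation theory is governed by the second complex
structure, so we must keep track of it. Call a solution \emph{admissible} if
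$(M,J)$ admits a K\"ahler metric and has the same Hodge numbers as $(M,I)$.

\begin{itemize}
\item[1.] \emph{Hodge types.} Let $F$ be admissible. The vector fields
$X_a=[z^a,\cdot]$ form a frame of $T^{0,1}_J$. We use them to identify
$(2,0)$-bivectors for $I$ with $(0,2)$-forms for $J$. Under this
identification, the derivative of $\tau$ when $F$ moves in the direction
$\theta$ is a fixed nonzero multiple of $\theta^{0,2}_J$.

Suppose that $\theta$ is closed, real and of type $(1,1)$ for $J$. For
$I$-holomorphic $\Omega$ we then have $\tr((F+s\theta)^{-1}\Omega)=O(s^2)$. So
by~\eqref{pointwise}, $[\Omega]\cdot[\theta]\cdot\alpha^{n-2}=0$, which shows
that $[\theta]$ has type $(1,1)$ for $I$. Comparing dimensions,
\begin{equation}\label{hodge}
H^{1,1}_J(M,\RR)=H^{1,1}_I(M,\RR).
\end{equation}
In particular $\alpha$ is a K\"ahler class for $J$, by
Proposition~\ref{coh}(a).

\item[2.] \emph{The implicit function theorem.} Consider the forms
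$F'=F+e+\Omega+\ba\Omega$, where $e$ is real and exact of class $C^{3,1/2}$,
and $\Omega$ is $I$-holomorphic. Let $\gamma',\tau'$ be the components of the
bracket of $F'$. For parameters $(t',T')$ near $(t,T)$, put
$\tau_{t'}=-\tfrac i4t'\sigma$, and view $\mathcal C=\tau'-\tau_{t'}$ as a
$(0,2)$-form for $J$. Let $\mathrm{pr}$ be the Hodge projection onto
$\ker\delbar_J$. We solve
\begin{equation}\label{IFT}
\mathrm{pr}\,\mathcal C=0,\qquad\Phi(\gamma',\tau')-m-\lambda=0
\end{equation}
for the unknowns $(e,\Omega,\lambda)$.

The first equation linearizes to $(e+\Omega+\ba\Omega)^{0,2}_J$.
By~\eqref{hodge} and the $\del\delbar$-lemma, this map is onto $\ker\delbar_J$,
and its kernel is given by $\Omega=0$, $e=i\del_J\delbar_Ju$. On this kernel
the second equation linearizes to $Pu-\dot\lambda$, by
Proposition~\ref{bochner}. The operator $P$ has index zero, and by the maximum
principle $Pu$ is constant only when $u$ is. So the linearization
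of~\eqref{IFT} is an isomorphism. Hence~\eqref{IFT} has a unique solution near
$F$ for each nearby $(t',T')$.

\item[3.] \emph{Openness.} Subtracting the Jacobi identity for $\tau_{t'}$ from
that for the bracket of $F'$ gives
\[
\sum_{\mathrm{cyclic}}\big([z^a,\mathcal C^{bc}]'
+\mathcal C^{ad}\del_d\tau_{t'}^{bc}\big)=0 .
\]
The commutator of $X_b$ and $X_c$ is $\del_d\tau^{bc}X_d$. So at $(F,t)$, the
operator applied here to $\mathcal C$ is exactly $\delbar_J$. Nearby, it
follows that $\|\delbar_J\mathcal C\|_{L^2}$ is at most an arbitrarily small
multiple of $\|\mathcal C\|_{W^{1,2}}$. On the other hand,
$\mathrm{pr}\,\mathcal C=0$ implies
$\|\mathcal C\|_{W^{1,2}}\leq C\|\delbar_J\mathcal C\|_{L^2}$. Hence
$\mathcal C=0$, and $F'$ is compatible with $t'\sigma$.

Proposition~\ref{coh}(b) now forces $\Omega=0$, so $F'$ is a solution.
Elliptic regularity for the system~\eqref{boch} shows that it is smooth,
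jointly with the parameters. It is admissible by the Kodaira--Spencer stability
theorem.

\item[4.] \emph{Closedness.} Let admissible solutions $F_j$ converge smoothly
to a solution $F$. By Step~1 and Corollary~\ref{current}, applied to $J_j$,
there are closed currents $S_j\in\alpha$, of type $(1,1)$ for $J_j$, with
$S_j\geq\frac1nF_j^{1,1}$. Their masses are bounded, since
\[
\int S_j\wedge(F_j^{1,1})^{n-1}\leq\int S_j\wedge F_j^{n-1}=\alpha^n .
\]
A weak limit is a K\"ahler current on $(M,J)$. A compact complex manifold with
a K\"ahler current lies in Fujiki's class $\mathcal C$~\cite{DP}, and a
manifold in this class with a $\del\delbar$-closed Hermitian form is
K\"ahler~\cite{Ch1}. The form $F^{1,1}_J$ is such a form, because $dF=0$. Thus
$(M,J)$ is K\"ahler. Hodge numbers are constant near a K\"ahler structure, so
$F$ is admissible.

\item[5.] \emph{Continuation.} At $t=0$ the form $\omega_0$ is an admissible
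solution for every $T$, and $\mathcal N(\omega_0)$ does not depend on $T$. Fix
$R$, take $\eps$ and $T_0$ from Proposition~\ref{apriori}, and enlarge $T_0$ so
that $\mathcal N(\omega_0)\leq\eps T_0/2$. For $T>T_0$, Steps~2 and~3 continue
$\omega_0$ uniquely to a branch $F_{t,T}$ of admissible solutions. Along the
branch, $\mathcal N$ is continuous and omits the interval $(\eps T/2,\eps T]$,
so it stays at most $\eps T/2$. By compactness and Step~4, the branch extends
over all of $[-R,R]$.

By uniqueness of continuation, $F_{t,T}$ is independent of $R$ and smooth in
$(t,T)$. We choose a smooth function $T(t)$ which is large enough on each
bounded interval, and set $F_t=F_{t,T(t)}$.
\end{itemize}

Together with Proposition~\ref{coh}(b) and (c), these steps prove our main
result.

\begin{theorem}\label{main}
Let $(M,I)$ be a compact connected K\"ahler manifold with holomorphic Poisson
structure $\sigma=IQ+iQ$, and let $\omega_0$ be any K\"ahler form.
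\begin{itemize}
\item[(i)] Suppose that $\sigma$ pairs to zero with every holomorphic 2-form.
Then there is a smooth family $\{F_t:t\in\RR\}$ of symplectic forms in the
class $[\omega_0]$, with $F_0=\omega_0$, such that
\[
J_t=I+tQF_t,\qquad g_t=-\tfrac12F_t(I+J_t)
\]
define generalized K\"ahler structures $(g_t,I,J_t)$ with Poisson tensor
$t\sigma$. The class $[\omega_0]$ is K\"ahler for every $J_t$. For $t\neq0$,
the structures $J_t$ and $I$ agree exactly on the zero locus of $\sigma$.
\item[(ii)] Otherwise, no class of type $(1,1)$ contains a form compatible with
$t\sigma$ for $t\neq0$. For $|t|$ large, neither does any class whose $(1,1)$
component is $[\omega_0]$.
\end{itemize}
\end{theorem}

In~\cite{Hi,G1} the second complex structure is the image of the first under a
Poisson flow. This feature also persists for all time.

\begin{corollary}\label{module}
Let $\omega_0$ be the curvature form of a positive Hermitian holomorphic line
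bundle with a Poisson module structure. Then Theorem~\ref{main}(i) applies, and
$J_t$ is the image of $I$ under an isotopy preserving $Q$, for all $t\in\RR$.
\end{corollary}
\begin{proof}
By~\cite[\S7]{G1} there is a real vector field $X$ with $L_XQ=0$ and
$L_XI=Q\omega_0$. The second equation shows that the form $\bar\rho$ of
Section~\ref{flowsec}, taken for the metric $\omega_0$, is a multiple of
$\delbar(i_{X^{1,0}}\omega_0)$. Hence $\rho$ is orthogonal to the holomorphic
2-forms, and $\sigma$ is traceless.

Put $G_t=tF_t$, so that $J_t=I+QG_t$ and $G_tJ_t+I^*G_t=0$. Differentiating the
last equation in $t$, and along $X$, shows that $\dot G_t$ and
$\omega_0+L_XG_t$ both have type $(1,1)$ for $J_t$. They are cohomologous, so
they differ by $dJ_t^*df_t$ for a smooth family of functions $f_t$. Since
$J_tQ+iQ$ is holomorphic, $L_{Qdf}J_t=Q\,dJ_t^*df$ for every $f$. Therefore
\[
\dot J_t=Q\dot G_t=L_{X+Qdf_t}J_t,
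\]
and the vector fields $X+Qdf_t$ preserve $Q$.
\end{proof}

Passing from $X$ to $X+Qdf_t$ amounts to changing the Hermitian metric on the
line bundle. The construction of~\cite{G1} holds this metric fixed, and we do
not claim that it then remains positive for all time.

\begin{example}
If $h^{2,0}(M)=0$, every Poisson structure is traceless. So on a Fano manifold,
or on any rationally connected projective manifold, every pair consisting of a
holomorphic Poisson structure and a K\"ahler class arises from a generalized
K\"ahler structure. The class need not be anticanonical, or even rational.
\end{example}

\section{Relation to the generalized K\"ahler cone}

The Calabi program of~\cite{ASU,APS} takes place in a fixed class containing a
form compatible with $\sigma$. Let $\mathcal K_\sigma\subset H^2(M,\RR)$ be the
set of such classes. Proposition~\ref{coh} and Theorem~\ref{main} determine it
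in the traceless case.

\begin{corollary}\label{cone}
If $\sigma$ is traceless, then $\mathcal K_\sigma$ is the K\"ahler cone of
$(M,I)$.
\end{corollary}

For general $\sigma$, let $\mathcal K'_\sigma$ be the set of classes which
satisfy~\eqref{constraint} and have K\"ahler $(1,1)$ component. We have shown
that $\mathcal K_\sigma\subset\mathcal K'_\sigma$, with equality for traceless
$\sigma$. Equality also holds when $c_1(M)=0$. Indeed, by Yau's theorem a class
in $\mathcal K'_\sigma$ is then represented by a taming form $F$ which is
parallel for a Ricci-flat metric. The bivector $(F^{-1})^{2,0}-\sigma/4$ is
parallel, and pairs to zero with all holomorphic 2-forms, so it vanishes.

These two cases can be combined by means of Beauville's splitting conjecture,
for which a proof is given in the preprint~\cite{OA}. The statement is: if the
tangent bundle of a compact K\"ahler manifold is the sum of two integrable
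holomorphic subbundles, then the universal cover splits as a corresponding
product. Only the following proposition depends on it.

\begin{prop}
Granting this splitting theorem, $\mathcal K_\sigma=\mathcal K'_\sigma$ for
every holomorphic Poisson structure on a simply connected compact K\"ahler
manifold.
\end{prop}
\begin{proof}
Suppose that $\tr(\sigma\Omega)\neq0$. We split the tangent bundle as
in~\cite{DPPT}. The endomorphism $N=\sigma\Omega$ has constant eigenvalues, not
all zero, so $T_{1,0}=\mathrm{im}\,N^n\oplus\ker N^n$ with nonzero first
summand. Multiplying $\Omega$ by a polynomial in $N$, we obtain a holomorphic
2-form $\Omega'$ with kernel $\ker N^n$, such that $\sigma\Omega'$ is the
projection onto $\mathrm{im}\,N^n$. Since $\Omega'$ is closed, its kernel is
integrable. On local first integrals of this foliation, the bracket of $\sigma$
is that of the transverse symplectic form $\Omega'$, so these functions are
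closed under the bracket. Their Hamiltonian vector fields span
$\mathrm{im}\,N^n$, which is therefore integrable too.

Applying the splitting theorem repeatedly, we write $M$ as a Poisson product
$Y\times Z$, with $Y$ holomorphic symplectic and $\sigma_Z$ traceless. We have
$H^2(M)=H^2(Y)\oplus H^2(Z)$, and the conditions defining $\mathcal K'_\sigma$
pass to each factor. Each factor then carries a compatible form in the required
class, and we take their sum.
\end{proof}

We do not know whether $\mathcal K_\sigma=\mathcal K'_\sigma$ for every
$\sigma$ when the fundamental group is arbitrary. Our estimates rely on making
the angle between $I$ and $J$ small. When $\sigma$ is not traceless, the class
of $F$ has a nonzero $(2,0)$ component, and this is no longer possible.

\end{document}
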